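\documentclass[11pt]{article}
\usepackage{amssymb, amsfonts, amsmath}
\usepackage{latexsym}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\demo}{\noindent {\it Proof. }}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\gen}[1]{\langle #1\rangle}

\title{Free-by-cyclic groups have linear-time conjugacy problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that the conjugacy problem in any finitely generated free-by-cyclic group is solvable in linear time on a
random access machine. The algorithm also writes down a conjugating element, so these groups have linear conjugator
length. We obtain the same time bound for the power conjugacy problem, and for the twisted conjugacy problem with
respect to a fixed automorphism of a free group of finite rank.
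\end{abstract}

\section{Introduction}

Recall that a group $G$ is \emph{free-by-cyclic} if it contains a free normal subgroup $F$ such that $G/F$ is cyclic.
In this paper $G$ is always finitely generated, although $F$ need not be. The basic examples are the mapping tori
 $$
G=\langle x_1,\ldots ,x_r,t \; :\; t^{-1}x_it=x_i\phi \rangle
 $$
of automorphisms $\phi$ of free groups of finite rank. Bogopolski, Martino, Maslakova and Ventura~\cite{BMMV} solved
the conjugacy problem when $F$ has finite rank, with no estimate of the running time. We obtain the best possible
estimate.

\begin{thm}\label{main}
Let $G$ be a finitely generated free-by-cyclic group. There is an algorithm which, given words $u,v$ of total length
$n$ in the generators, decides in time $O(n)$ whether they are conjugate in $G$ and, if so, writes down a word $g$
with $g^{-1}ug=v$.
\end{thm}

As in~\cite{EH}, time is measured on a random access machine. Arithmetic with integers of $O(\log n)$ bits has unit
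cost, and all the integers we use are bounded by a polynomial in $n$. The group is fixed: implied constants depend on
it, and any finite amount of information about it may be built into the algorithm. Writing a letter takes a step, so
a word produced in linear time has linear length. When $G/F$ is infinite, no algorithm can be faster, because changing
one letter of the input can change its image in $G/F$.

Theorem~\ref{main} is due to Epstein and Holt~\cite{EH} when $G$ is hyperbolic, and this includes the case where $G/F$
is finite. Much less was known for the other groups. Bridson and Groves~\cite{BG} gave a second solution to the
conjugacy problem for $F$ of finite rank, and Linton~\cite{Lin} removed the restriction on the rank. Schleimer~\cite{Sch}
solved the word problem in polynomial time. The closest earlier work is that of Bridson, Riley and Sale~\cite{BRS1}.
They proved polynomial time and linear conjugator length for the hydra groups, given by $x_1\phi=x_1$ and
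$x_i\phi=x_ix_{i-1}$, and raised both questions for general $\phi$; see also \cite[Open problem~4.16]{BRS2}.
Theorem~\ref{main} answers both. To our knowledge, the linear time bound is new even for the word problem.

Let us call a group $G$ \emph{fibred} if it comes with a non-zero homomorphism $\chi\colon G\to\Z$ whose kernel $F$ is
free of finite rank. By the \emph{rank} of $G$ we mean that of $F$. We call $G$ \emph{polynomial} if, for some $t$ such
that $\chi(t)$ generates $\chi(G)$, and for every $w\in F$, the cyclically reduced length of $t^{-k}wt^k$ in $F$ is
bounded by a polynomial in $k\geq 0$. We use three structural results.

\begin{thm}[Gautero--Lustig, Ghosh, Dahmani--Li; see {\cite[Theorems 1.1 and 1.2]{DK}}]\label{relhyp}
A fibred group $G$ is hyperbolic relative to a finite family of polynomial fibred subgroups (which may be empty, or
may be $\{G\}$).
\end{thm}

\begin{thm}[Linton, {\cite[Theorem 1.1]{Lin}}]\label{linton}
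Let $G$ be finitely generated, free-by-(infinite cyclic) and not free. Then $G$ is hyperbolic relative to a finite
family of subgroups, each isomorphic to the mapping torus of an injective endomorphism of a free group of finite rank.
\end{thm}

\begin{thm}[Bestvina--Handel, \cite{BH}]\label{tree}
A polynomial fibred group $G$ of positive rank acts without inversions on a tree $T$, in such a way that $F$ has
trivial edge stabilizers and finitely many orbits of edges. The vertex stabilizers in $G$, with the restrictions of
$\chi$, are polynomial fibred groups of smaller rank.
\end{thm}

The last statement is a standard consequence of \cite[Theorem~5.12]{BH}. Represent conjugation by $t$ by a relative
train track map on a graph with no vertices of valence one. The top stratum does not grow exponentially, so its edges
are permuted modulo the lower strata. To obtain $T$, collapse the components of the preimage of the lower strata in
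the universal cover, and subdivide the remaining edges. The vertex stabilizers in $F$ are then trivial or proper free
factors.

We reduce Theorem~\ref{main} to the polynomial case, and this requires more than the conjugacy problem for polynomial
groups. A \emph{calculator} for a group $H$ and a finite set $B\subseteq H$ is a data structure which stores elements
of $H$ and performs three operations on demand:
\begin{itemize}
\item create $b^k$, for $b\in B$ and $k\in\Z$;
\item replace two stored elements by their product;
\item test whether a stored element is trivial.
\end{itemize}
We require that any $N$ operations with exponents $|k|\leq R$ take total time $O(N)$, and use only integers bounded by
a polynomial in $N+R$. A \emph{normal form} for $H$ is an injective map from $H$ to the set of finite strings of
integers. Say that a finitely generated group $H$ is \emph{fast} if it has a calculator for every finite subset, has a
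normal form computable from words in linear time, and satisfies the conclusion of Theorem~\ref{main}.

\begin{prop}\label{red}
Let $G$ be a finitely generated torsion-free group which is hyperbolic relative to finitely many fast subgroups. Then
the conclusion of Theorem~\ref{main} holds for $G$.
\end{prop}

\begin{thm}\label{poly}
Every polynomial fibred group is fast.
\end{thm}

For finite $G/F$, Theorem~\ref{main} is contained in~\cite{EH}. For infinite $G/F$, it follows from
Proposition~\ref{red}, Theorem~\ref{poly} and Lemma~\ref{struct} below. It also gives linear time for the two problems
on which the algorithm of~\cite{BMMV} is based.

\begin{cor}
Fix an automorphism $\phi$ of a free group $F$ of finite rank. Given $u,v\in F$, one can decide in linear time whether
$(g\phi)^{-1}ug=v$ for some $g\in F$. One can also decide in linear time whether $u\phi^k$ is conjugate to $v$ in $F$
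for some $k\in\Z$, and find such a $k$.
\end{cor}

Indeed, the first condition says that $tu$ and $tv$ are conjugate in the mapping torus, since a conjugating element
can be moved into $F$ by multiplying it by a power of $tu$. The second says that $u$ and $v$ are conjugate in the
mapping torus, and $k$ is the exponent sum of $t$ in a conjugating element.

In the last section we treat the power conjugacy problem, which was also shown to be solvable in~\cite{BMMV}.

\begin{thm}\label{pcp}
Let $G$ be a finitely generated free-by-cyclic group. Given words $u,v$, one can decide in linear time whether there
are $p,q\in\Z$ and $g\in G$ with $g^{-1}u^pg=v^q\neq 1$, and find $p$, $q$ and $g$ if they exist.
\end{thm}

\medskip

Some remarks on the origin and the scope of the arguments are in order.

The plan of using relative hyperbolicity, and then splittings over cyclic groups, is suggested in~\cite{BRS1}.
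Polynomial-time algorithms for relatively hyperbolic groups were given by Bumagin~\cite{Bum} and by Antol\'{\i}n and
Ciobanu~\cite{AC}, and our local rewriting in Section~\ref{conj} is close to theirs. The use of lexicographically
least lines, followed by string matching, comes from~\cite{EH}, where such lines are credited to Delzant. Words
containing compressed powers are studied by Lohrey and Wei{\ss}~\cite{LW}, and the encoding by differences in
Lemma~\ref{axes} resembles Baker's parameterized matching~\cite{Ba}.

We make no claim about the running time when $\phi$ is part of the input, nor about linear time on a Turing machine.

We close the introduction with two lemmas needed later.

\begin{lem}\label{struct}
A finitely generated free-by-(infinite cyclic) group $G$ is hyperbolic relative to a finite family of polynomial
fibred subgroups.
\end{lem}

\demo This is clear if $G$ is free. Otherwise, let $P$ be one of the subgroups in Theorem~\ref{linton}. It is the
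fundamental group of a finite aspherical 2-complex of Euler characteristic zero. If $P\leq F$ then $P\cong\Z$, which
is fibred of rank zero. If not, $P\cap F$ is free and $P/(P\cap F)\cong\Z$. The rational homology groups of the
corresponding infinite cyclic cover are finitely generated $\Q[t^{\pm1}]$-modules whose ranks have alternating sum
zero. Now $H_0$ has rank zero and $H_2=0$. So $H_1(P\cap F;\Q)$ is a torsion module, and has finite dimension over
$\Q$. Thus $P$ is fibred. Apply Theorem~\ref{relhyp} to each $P$, and use the transitivity of relative hyperbolicity
\cite[Corollary~1.14]{DS}. $\Box$

\begin{lem}\label{kmp}
Given non-empty strings $V,W_1,\ldots,W_k$, one can find the indices $i$ for which the bi-infinite periodic sequence
$W_i^{\infty}$ is a shift of $V^{\infty}$, together with a shift for each, in time linear in the total length.
\end{lem}

\demo We use the linear-time string matching algorithm of~\cite{KMP}. The primitive root of a string $W$ is found from
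the second occurrence of $W$ in $WW$. Two periodic sequences are shifts of each other if and only if their primitive
roots have equal length and one occurs in the square of the other. We run this last search only when the lengths are
equal. $\Box$

\medskip

The lemma also applies to sequences whose terms are themselves strings, by inserting separators. Nested lists are
always written as strings in this way.

\section{The word problem}\label{word}

The proof of Theorem~\ref{poly} is by induction on the rank. In rank zero $\chi$ is injective, and all three
properties are clear. So let $G$ be polynomial of positive rank, and let $T$ be the tree in Theorem~\ref{tree}. We
write $\ell(g)$ for the translation length of $g$ on $T$. The action need not be acylindrical, but the following lemma
will serve instead.

\begin{lem}\label{basic}
\begin{enumerate}
\item[(i)] If $g,g'\in G$ send some edge of $T$ to the same edge and $\chi(g)=\chi(g')$, then $g=g'$.
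\item[(ii)] If the axes of two hyperbolic elements $a,b$ share more than $\ell(a)+\ell(b)$ edges, then they are equal.
\end{enumerate}
\end{lem}

\demo In (i), $g^{-1}g'$ lies in $F$ and fixes an edge. In (ii), we may assume that $a$ and $b$ translate in the same
direction along the overlap. Then $ab$ and $ba$ agree on its first edge. By~(i) they are equal, and commuting
hyperbolic elements have the same axis. $\Box$

\bigskip

We fix the usual notation of Bass--Serre theory. Each vertex $o$ of $G\backslash T$ has a chosen lift $\tilde o$, with
stabilizer $G_o$. Edge stabilizers are infinite cyclic, and $\chi$ is injective on them. For an oriented edge $e$
ending at $o$, let $a_e\in G_o$ be the generator of the image of the edge group with $\chi(a_e)>0$. The edge letters
represent elements of $G$, with $\bar e=e^{-1}$ and $e\,a_e\,\bar e=a_{\bar e}$. As a $G_o$-set, the set of edges at
$\tilde o$ is the disjoint union of the sets $G_o/\gen{a_e}$, over the edges $e$ ending at $o$.

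A \emph{path} is an expression $x_0e_1x_1\cdots e_mx_m$, where $e_1\cdots e_m$ is an edge path in $G\backslash T$ with
vertices $o_0,\ldots,o_m$, and $x_i\in G_{o_i}$. Put $g_0=1$ and $g_i=x_0e_1\cdots x_{i-1}e_i\in G$. The path lifts to
an edge path in $T$ with vertices $g_i\tilde o_i$. The lift enters and leaves its $i$-th vertex through the edges
\begin{equation}\label{turn}
g_i\gen{a_{e_i}} \qquad\mbox{and}\qquad g_ix_i\gen{a_{\bar e_{i+1}}}.
\end{equation}
So it backtracks exactly at the \emph{pinches}, that is, at the subpaths $e\,x\,\bar e$ with $x\in\gen{a_e}$. A path
without pinches is \emph{reduced}. A closed path $y=e_1x_1\cdots e_mx_m$ with $m\geq1$ is \emph{cyclically reduced} if
$yy$ is reduced. In this case $y^\infty$ lifts to the axis of $y$, and $\ell(y)=m$.

When the $x_i$ are given as words, the \emph{length} of a path is $m$ plus the sum of their lengths. A word in the
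generators of $G$ can be rewritten in linear time as a path between any two prescribed vertices.

\begin{prop}\label{calc}
A polynomial fibred group has a calculator for every finite subset $B$.
\end{prop}

\demo We may assume that $B=B^{-1}$, and that only powers with $k\geq1$ are created. Write each $b\in B$ as
$cyc^{-1}$, where $c$ is a reduced path starting at a base vertex, and $y$ is an element of a vertex group or a
cyclically reduced path. By induction, take calculators for the vertex groups, for finite sets containing the $a_e$ and
all the vertex elements occurring in the paths $c^{\pm1}$ and $y$.

We record the value of $\chi$ on each stored vertex element $z$. Then $O(1)$ operations decide whether
$z\in\gen{a_e}$. Indeed, the only possible exponent is $k=\chi(z)/\chi(a_e)$. If this is an integer, we multiply $z$ by
$a_e^{-k}$, test the result, and multiply by $a_e^k$ again.

A \emph{block} is a single edge letter, or a subpath of one of the periodic paths $y^\infty$ which begins and ends
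with an edge letter. It is described by $O(1)$ integers, and the value of $\chi$ on any of its subpaths is computed in
constant time. We store a reduced path as a doubly linked list
 $$
z_0\,\beta_1\,z_1\cdots\beta_r\,z_r,
 $$
where the $\beta_i$ are blocks and the $z_i$ are held in the calculators of the vertex groups. Elements of $G$ are
stored as closed paths at the base vertex. Such an element is trivial if and only if $r=0$ and $z_0=1$. To create
$b^k$ we multiply $c$, $y^k$ and $c^{-1}$. Here $y^k$ is either a power in a vertex group, or a single block followed
by a vertex element.

It remains to multiply. Join the two lists, and multiply the two vertex elements at the junction to obtain an element
$z$. The only possible pinch is at $z$. If one side has no blocks, we are done. Otherwise let $\beta$ and $\beta'$ be
the blocks next to $z$, and begin a \emph{round}, as follows.

Test whether there is a pinch $e\,z\,\bar e$. If not, the multiplication is finished. If $z=a_e^k$ gives a pinch,
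remove $e$ from $\beta$ and $\bar e$ from $\beta'$, and replace $z$ by $x\,a_{\bar e}^k\,x'$. Here $x$ and $x'$ are the
vertex elements just before $e$ and just after $\bar e$. Each is either a constant taken from a block, or a stored
element if that block has been used up. Repeat this step. The round ends when one of the two blocks is used up, and we
then begin a new one.

Let $M$ exceed twice the largest of the numbers $\ell(y)$. Suppose that $M$ pinches have been removed in one round and
neither block is used up. The lifts of $\beta$ and $\beta'$ lie on axes of conjugates of two of the elements $y$, and
these axes share $M$ edges. By Lemma~\ref{basic}(ii), they coincide. So the cancellation will continue for $j$ more
edges, where $j$ is the smaller of the numbers of edges left in $\beta$ and $\beta'$. The subpath formed by the last
$j$ edges of $\beta$, the element $z$ and the first $j$ edges of $\beta'$ therefore represents a power of some
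$a_{\bar e}$. We find the exponent from $\chi$, remove all $j$ pinches at once, and so end the round.

Thus a round takes $O(1)$ steps and $O(1)$ operations in the vertex groups. In each multiplication, every round but
the last destroys a block. Blocks arise only from creations, $O(1)$ at a time. So $N$ operations require $O(N)$ steps
and $O(N)$ operations in the vertex groups, and take time $O(N)$.

Finally, define the weight of a path $x_0e_1\cdots e_mx_m$, with its blocks written out, to be
$\sum|\chi(x_i)|+\sum(1+|\chi(e_i)|)$. A creation adds $O(R)$ to the total weight of the stored paths, and a
multiplication does not increase it. So the integers used here, including the exponents passed to the vertex groups,
are $O(NR)$. By induction, all integers are polynomially bounded. $\Box$

\begin{lem}\label{britton}
The following can be done in linear time.
\begin{enumerate}
\item[(i)] Given a path, find a reduced path with the same ends and the same value in $G$. In particular, given words
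$g,g'$, find the distance from $g\tilde o$ to $g'\tilde o'$.
\item[(ii)] Given a word $u$, find a word $c$ and an expression for $c^{-1}uc$, either as a word in a vertex group or
as a cyclically reduced path.
\end{enumerate}
\end{lem}

\demo (i) Read the path from left to right, keeping a reduced path for the part already read. Keep each vertex element
both in a calculator and as a list of generators and powers. When a pinch $e\,a_e^k\,\bar e$ appears, delete it and
append the single term $a_{\bar e}^k$ to the preceding vertex element. This takes linear time by
Proposition~\ref{calc}. The powers which survive to the end represent disjoint subpaths of the input. Evaluating
$\chi$ shows that each exponent is at most a constant times the length of its subpath. So these powers can be written
out in linear time.

(ii) Let reduced closed paths for $u$ and $u^2$ have $m_1$ and $m_2$ edges. Then $\ell(u)=\max(0,m_2-m_1)$, and the
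vertex reached after $(m_1-\ell(u))/2$ edges of the first path is fixed by $u$ or lies on its axis. Conjugate by this
initial subpath and reduce. If edges remain, conjugate by the first vertex element as well. $\Box$

\section{The double coset problem}\label{cosets}

To compare two axes in $T$ we need names for double cosets of edge groups. We must also record how each element sits
in its double coset, and $\chi$ allows us to do this with integers.

A \emph{coding} of a $G$-set assigns to each point $\pi$ a string $c(\pi)$ and a non-empty set $h(\pi)\subseteq\Z$,
called its \emph{height}, such that for all $\pi,\pi'$ and all $s\in\Z$,
\begin{equation}\label{code}
\exists\, g\in G \ \big(g\pi=\pi',\ \chi(g)=s\big)
\quad\Longleftrightarrow\quad c(\pi')=c(\pi) \mbox{ and } h(\pi')=h(\pi)+s .
\end{equation}
We require that $h(\pi)$ be either a single integer, in which case $\pi$ is called \emph{rigid}, or a union of residue
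classes modulo a fixed $d\geq 1$. When finitely many codings are in use, we take the same $d$ for all of them.

\begin{prop}\label{pairs}
Let $G$ be a polynomial fibred group and let $a,b\in G\setminus F$. The $G$-set $G/\gen a\times G/\gen b$ has a coding
such that, for a word $x$ of length $n$ and $\pi=(\gen a,x\gen b)$, both $c(\pi)$ and $h(\pi)$ can be computed in
linear time, and $|h(\pi)|=O(n+1)$ if $\pi$ is rigid. Moreover, $G$ has a normal form computable in linear time.
\end{prop}

In rank zero the $G$-set is finite. Choose a point $\pi_0$ in each orbit, let $c(\pi)$ name the orbit of $\pi$, and put
$h(\pi)=\{\chi(g):g\pi_0=\pi\}$. So assume that the rank is positive, and that the proposition holds for the vertex
groups.

For each $o$, fix a finite family of elements of $G_o\setminus F$, including the $a_e$ for the edges $e$ ending at
$o$. A \emph{mark} at the vertex $g\tilde o$ is a coset $g\gen{a'}$, together with the member $a'$ of this family. In
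particular, the edges at a vertex are marks. A \emph{turn} is an ordered pair of marks at the same vertex.

The turns at $\tilde o$ are coded, as a $G_o$-set, by induction. We include in the string the vertex $o$ and the types
of the two marks. For such a turn $\pi$ and $g\in G$, put
 $$
c(g\pi)=c(\pi), \qquad h(g\pi)=h(\pi)+\chi(g).
 $$
Property~(\ref{code}) for $G_o$ shows that this is well defined, and that it is a coding of the $G$-set of all turns.

A \emph{chain} is a finite or bi-infinite sequence of turns in which the second mark of each turn and the first mark
of the next are the same edge of $T$.

\begin{lem}\label{chain}
Let $(\pi_i)$ and $(\pi_i')$ be chains with the same index set, and let $s\in\Z$. There is $g\in G$ with $\chi(g)=s$
and $g\pi_i=\pi_i'$ for all $i$ if and only if $c(\pi_i')=c(\pi_i)$ and $h(\pi_i')=h(\pi_i)+s$ for all $i$.
\end{lem}

\demo Necessity is clear. Conversely, (\ref{code}) gives elements $g_i$ with $g_i\pi_i=\pi_i'$ and $\chi(g_i)=s$. The
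elements $g_i$ and $g_{i+1}$ agree on an edge, so they are equal by Lemma~\ref{basic}(i). $\Box$

\bigskip

\noindent \emph{Proof of Proposition~\ref{pairs}.} We write $(P,Q)$ for a pair of cosets.

\smallskip
\emph{Case 1: $a$ and $b$ are elliptic.} After conjugating them, which changes the $G$-set only up to isomorphism, we
may assume that they lie in vertex groups. So we can regard $P$ and $Q$ as marks. If the geodesic between their
vertices has edges $\varepsilon_1,\ldots,\varepsilon_m$, consider the chain
 $$
\pi_0=(P,\varepsilon_1),\quad \pi_1=(\varepsilon_1,\varepsilon_2),\quad\ldots,\quad \pi_m=(\varepsilon_m,Q).
 $$
If $m=0$, the chain is the single turn $(P,Q)$. For $\sigma\in\Z$, let $W(\sigma)$ be the list of the pairs
$(c(\pi_i),h(\pi_i)-\sigma)$, and define $W'$ in the same way for a second pair $(P',Q')$. By Lemma~\ref{chain}, an
element $g$ with $\chi(g)=s$ sending $(P,Q)$ to $(P',Q')$ exists if and only if $W'(\sigma+s)=W(\sigma)$ for some,
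equivalently for every, $\sigma$.

If the chain has a rigid turn, let $h(P,Q)$ be the height of the first one. Otherwise $W$ is $d$-periodic, and we let
$h(P,Q)$ be the set of $\sigma$ for which $W(\sigma)$ is lexicographically least. In both cases, put
$c(P,Q)=W(\sigma)$ with $\sigma\in h(P,Q)$. Then (\ref{code}) holds.

To compute these data, find a reduced path $x_0e_1\cdots e_mx_m$ for $x$ by Lemma~\ref{britton}. By~(\ref{turn}), the
turn $\pi_i$ is coded by applying the proposition to $x_i$ in its vertex group, and adding $\chi(g_i)$ to the height.
The total time is linear, and rigid heights are $O(n+1)$.

\smallskip
\emph{The normal form.} Fix an edge $e$. For $x\in G$ let $\pi=(\gen{a_e},x\gen{a_e})$, and put
$\nu(x)=(c(\pi),h(\pi),\chi(x))$. This is computable in linear time by Case~1. Suppose that $\nu(x)=\nu(x')$.
By~(\ref{code}), some $g\in F$ fixes the coset $\gen{a_e}$ and sends $x\gen{a_e}$ to $x'\gen{a_e}$. Then $g=1$, so
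$x\gen{a_e}=x'\gen{a_e}$, and $\chi(x)=\chi(x')$ gives $x=x'$.

\smallskip
\emph{Case 2: $a$ or $b$ is hyperbolic.} By symmetry, suppose that $a$ is. Fix a vertex $o_a$ on the axis of $a$, and
a vertex $o_b$ which is fixed by $b$ or lies on its axis. For $P=g\gen a$, let $L_P$ be the oriented axis of
$gag^{-1}$. For $Q=g\gen b$, let $L_Q$ be the axis of $gbg^{-1}$ if $b$ is hyperbolic, and the vertex $go_b$ otherwise.

In most situations we shall choose an element $g_P\in P$, depending equivariantly on $(P,Q)$. Given such a choice, let
$g_Q$ be the unique element of $Q$ with $0\leq\chi(g_Q)-\chi(g_P)<|\chi(b)|$, and put
\begin{equation}\label{rigid}
c(P,Q)=\nu(g_P^{-1}g_Q),\qquad h(P,Q)=\chi(g_P).
\end{equation}
Then (\ref{code}) holds for these pairs, the required element being $g_{P'}g_P^{-1}$.

Suppose first that $L_Q\neq L_P$ as subsets of $T$. By Lemma~\ref{basic}(ii), the projection of $L_Q$ to $L_P$ is a
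segment with at most $\ell(a)+\ell(b)$ edges. We let $g_P$ be the unique element of $P$ such that the first vertex of
this segment lies in the half-open interval $g_P[o_a,ao_a)$, and we use~(\ref{rigid}).

Now suppose that $L_Q=L_P$. For $g\in P$, let $\hat g$ be the unique element of $Q$ such that the signed distance from
$go_a$ to $\hat go_b$ along $L_P$ lies in $[0,\ell(b))$. Put $y(g)=g^{-1}\hat g$. Let $\alpha=a^{\ell(b)}$ and
$\beta=b^{\pm\ell(a)}$, with the sign chosen so that $g\alpha g^{-1}$ and $\hat g\beta\hat g^{-1}$ act in the same way
on $L_P$. Then $\widehat{g\alpha}=\hat g\beta$, and so
 $$
y(g\alpha)=\alpha^{-1}y(g)\beta,\qquad \chi(y(g\alpha))=\chi(y(g))+\kappa,
\qquad\mbox{where } \kappa=\chi(\beta)-\chi(\alpha).
 $$
If $\kappa\neq0$, exactly $\ell(b)$ elements $g\in P$ satisfy $0\leq\chi(y(g))<|\kappa|$. We let $g_P$ be the one with
the least value of $\chi$, and use~(\ref{rigid}).

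If $\kappa=0$, then $g\alpha g^{-1}=\hat g\beta\hat g^{-1}$ by Lemma~\ref{basic}(i), so $y(g\alpha)=y(g)$. We let
$c(P,Q)$ be the least of the finitely many strings $\nu(y(g))$, $g\in P$, and we let $h(P,Q)$ be the set of values of
$\chi$ on the elements $g$ attaining it. This set is periodic modulo $\chi(\alpha)$. The direct implication
in~(\ref{code}) follows from equivariance. For the converse, choose $g\in P$ and $g'\in P'$ attaining the minimum, with
$\chi(g')=\chi(g)+s$. Then $g'g^{-1}$ sends $P$ to $P'$, and sends $\hat g$ to $\widehat{g'}$, hence $Q$ to $Q'$.

It remains to compute these data for $P=\gen a$ and $Q=x\gen b$. Write $d_T$ for the distance in $T$. For a vertex $w$
and any $J\geq d_T(o_a,w)$, the projection of $w$ to $L_P$ lies at signed distance
 $$
\frac12\big(d_T(a^{-J}o_a,w)-d_T(a^Jo_a,w)\big)
 $$
from $o_a$. By Lemma~\ref{britton}, this takes linear time to compute if $w$ is given by a word of length $O(n+1)$. If
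$b$ is elliptic, we project $xo_b$. If $b$ is hyperbolic, we project the two vertices $xb^{\pm I}o_b$, where
$I=d_T(o_a,xo_b)+\ell(a)+\ell(b)+1$. Their projections are more than $\ell(a)+\ell(b)$ apart exactly when $L_Q=L_P$.
Otherwise they are the ends of the projection of $L_Q$. When $L_Q=L_P$, the positions of $xo_b$ and $xbo_b$ determine
the map $g\mapsto\hat g$.

In every case we need only $O(1)$ elements $a^j\in P$ and $xb^{j'}\in Q$. The exponents are $O(n+1)$, and are found by
$O(1)$ arithmetic operations. So we evaluate $\nu$ on $O(1)$ words of linear length, and rigid heights are $O(n+1)$.
$\Box$

\section{The conjugacy problem}\label{conj}

We first finish the polynomial case, keeping the notation above.

\begin{lem}\label{axes}
Given cyclically reduced paths $u,v$ of total length $n$, one can decide in linear time whether some $g\in G$ sends
the oriented axis of $v$ to that of $u$, and find such a $g$.
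\end{lem}

\demo Let $(\pi_i)$ and $(\pi_i')$ be the chains of turns along the axes of $u$ and $v$, and let $m=\ell(u)$. Then
$\pi_{i+m}=u\pi_i$, so $c(\pi_{i+m})=c(\pi_i)$ and $h(\pi_{i+m})=h(\pi_i)+\chi(u)$. We compute these data along one
period in linear time, using~(\ref{turn}) and Proposition~\ref{pairs} in the vertex groups. We do the same for $v$. By
Lemma~\ref{chain}, we must look for integers $r,s$ such that
\begin{equation}\label{match}
c(\pi_{i+r})=c(\pi_i') \quad\mbox{and}\quad h(\pi_{i+r})=h(\pi_i')+s \qquad\mbox{for all } i\in\Z.
\end{equation}
This is impossible if exactly one of the two chains has rigid turns.

Suppose that both have rigid turns. Let $\eta_i$ be the height of the last rigid turn strictly before $\pi_i$, and put
$\lambda_i=(c(\pi_i),h(\pi_i)-\eta_i)$. This sequence has period $m$. Define $\eta_i'$ and $\lambda_i'$ similarly.
If (\ref{match}) holds then $\lambda_{i+r}=\lambda_i'$ for all $i$. Conversely, if $\lambda_{i+r}=\lambda_i'$ for all
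$i$, then the rigid turns correspond, and so do the differences between their successive heights. Hence
$\eta_{i+r}-\eta_i'$ is a constant $s$, and (\ref{match}) holds. So we apply Lemma~\ref{kmp}.

If neither chain has rigid turns, only $s$ modulo $d$ matters. For each $s\in\{0,\ldots,d-1\}$ we apply
Lemma~\ref{kmp} to the sequences $(c(\pi_i),h(\pi_i)-s)$ and $(c(\pi_i'),h(\pi_i'))$, which have periods $d\ell(u)$ and
$d\ell(v)$.

When (\ref{match}) has a solution, we obtain one with $0\leq r<dm$ and $s=O(n)$. The corresponding element $g$ sends
the first edge of the axis of $v$ to the $(r+1)$-st edge of the axis of $u$. By~(\ref{turn}), it has the form
$g_{r+1}\,a_e^k\,(g_1')^{-1}$, where $g_{r+1}$ and $g_1'$ are initial subpaths of $u^d$ and $v$. The equation
$\chi(g)=s$ determines $k$, and $k=O(n)$. $\Box$

\bigskip

\noindent \emph{Proof of Theorem~\ref{poly}.} In view of Propositions~\ref{calc} and~\ref{pairs}, only the conjugacy
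problem remains. By Lemma~\ref{britton}, we may assume that each of $u,v$ is a cyclically reduced path or a word in a
vertex group. If they are of different kinds, they are not conjugate.

Suppose that both are cyclically reduced. If they are conjugate, then $\ell(u)=\ell(v)$, $\chi(u)=\chi(v)$, and
Lemma~\ref{axes} finds an element $g$. Conversely, if these three conditions hold, then $u$ and $gvg^{-1}$ act in the
same way on the axis of $u$. They are then equal, by Lemma~\ref{basic}(i).

Suppose that both lie in vertex groups. Form a graph whose vertices are $u$, $v$ and those powers $a_e^k$ with
$\chi(a_e^k)=\chi(u)$, each regarded as an element of its own vertex group. There are $O(1)$ of these, and they are
words of length $O(n)$. Join $a_e^k$ to $a_{\bar e}^k$, and join two elements of the same vertex group if they are
conjugate in it. By induction, this graph and conjugating elements for its edges are found in linear time. A route
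from $u$ to $v$ in the graph gives a conjugating element in $G$.

Conversely, let $g^{-1}ug=v$, and write $g$ as a reduced path $x_0e_1\cdots e_mx_m$ from the vertex of $u$ to that of
$v$. Then $u$ fixes both ends of the lift of this path, hence the whole lift. Conjugating $u$ successively by
$x_0,e_1,x_1,\ldots,x_m$ therefore traces a route from $u$ to $v$ in the graph. $\Box$

\bigskip

We turn to Proposition~\ref{red}. For the rest of this section, $G$ is finitely generated and hyperbolic relative to a
finite family of fast subgroups $H_j$. We assume that $G$ is torsion-free or that the family is empty; the second
alternative is needed only in Section~\ref{power}.

Fix a finite symmetric generating set $S$ of $G$, containing a symmetric generating set $S_j$ of each $H_j$. A
\emph{letter} is now an element of $S$, or a \emph{parabolic letter}, that is, a non-trivial element of some $H_j$
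together with the index $j$. Let $\Gamma$ be the Cayley graph of $G$ with respect to all these letters. An edge
labelled by a parabolic letter from $H_j$ lies in a left coset of $H_j$, which we call \emph{its coset}. We use the
following facts.

\begin{enumerate}
\item[(R1)] The graph $\Gamma$ is hyperbolic~\cite{Os1}. So there are $K\geq2$ and $\lambda$ such that every path whose
subpaths with at most $K$ edges are geodesic is a $(\lambda,\lambda)$-quasi-geodesic \cite[III.H.1.13]{BrH}. We call
such a path a \emph{local geodesic}. Increasing $K$, we may assume that a local geodesic whose ends are at distance at
most one is a geodesic. In particular, no two of its edges have the same coset.

\item[(R2)] There is a finite set $\Phi$ of parabolic letters such that, in a closed path with at most $2K+2$ edges,
every parabolic edge which shares its coset with no other edge of the path has its label in $\Phi$
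\cite[Lemma~2.27]{Os1}.

\item[(R3)] For each $\mu$ there is $\epsilon$ with the following property. If a local geodesic and a
$(\mu,\mu)$-quasi-geodesic have the same ends, then each vertex of the first is within distance $\epsilon$, in the word
metric of $S$, of a vertex of the second \cite[Proposition~3.15]{Os1}.

\item[(R4)] An element $v$ of infinite order which is not conjugate into any $H_j$ is called \emph{loxodromic}. It has
positive translation length on $\Gamma$ \cite[Corollary~4.20]{Os1}, and
$E(v)=\{g: g^{-1}v^kg=v^{\pm k} \mbox{ for some } k\geq1\}$ is virtually cyclic \cite[Theorem~4.3]{Os2}. If $G$ is
torsion-free, then $E(v)$ is cyclic, and $H_i\cap gH_jg^{-1}=1$ unless $i=j$ and $g\in H_i$
\cite[Proposition~2.36]{Os1}.
\end{enumerate}

Call a letter \emph{short} if it belongs to $S$ or $\Phi$, and \emph{long} otherwise. Consider a factor $ywz$ of a word
in the letters, where $w$ consists of at most $K$ short letters (possibly none), and each of $y,z$ is either a
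parabolic letter or empty. Let $Y$ be the subgroup $H_i$ to which $y$ belongs, or the trivial subgroup if $y$ is empty.
Define $Z$ from $z$ in the same way. We allow two \emph{moves}.

\begin{enumerate}
\item[(M1)] If $w=fw'f'$ in $G$, with $f\in Y$, $f'\in Z$ and $w'$ a word with fewer letters than $w$, replace $ywz$ by
$(yf)\,w'\,(f'z)$.
\item[(M2)] If $y$ and $z$ are letters from the same $H_i$ and $w$ represents an element of $H_i$, replace $ywz$ by a
single letter.
\end{enumerate}
Letters which become trivial are deleted. Each move reduces the number of letters. There are only finitely many
triples $(Y,w,Z)$, so we fix a table containing one choice of $f,w',f'$ for each triple that admits (M1), and the value
of $w$ for each triple that admits (M2).

\begin{lem}\label{moves}
A finite or bi-infinite word admitting no move labels a local geodesic.
\end{lem}

\demo We first claim that two edges with at most $K$ edges between them cannot have the same coset. Otherwise, choose
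such a pair as close together as possible, and let $w$ be the subpath between them. Close up $w$ with at most one edge
of that coset. By minimality, no parabolic edge of $w$ shares its coset with another edge of this closed path. By (R2),
all the letters of $w$ are short, so (M2) applies. This proves the claim.

Now let $w$ be a subpath with at most $K$ edges. Let $A$ be either its initial vertex or, if the preceding edge is
parabolic, the coset of that edge. Choose $B$ in the same way at the other end. We prove that $w$ is a shortest path
from $A$ to $B$, by induction on its number of long letters. If there are none, this holds because (M1) does not apply.

Otherwise write $w=w_1\,y\,w_2$ with $y$ long, and let $C$ be the coset of $y$. Let $w'$ be a shortest path from $A$ to
$B$. The paths $w$ and $w'$, with at most one edge in each of $A$ and $B$, form a closed path with at most $2K+2$
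edges. By (R2), another edge $y'$ of this closed path has coset $C$. By the claim, $y'$ belongs to $w'$, say
$w'=w_1'\,y'\,w_2'$. By induction, $w_1$ is a shortest path from $A$ to $C$, and $w_2$ is a shortest path from $C$ to
$B$. So $w$ is no longer than $w'$. $\Box$

\bigskip

A parabolic letter from $H_j$ will always be accompanied by a \emph{spelling}, that is, a word in $S_j$ representing
it. A letter of $S$ is its own spelling. The \emph{size} of a word in the letters is the total length of its spellings.

\begin{lem}\label{dehn}
Given a word $u$ of length $n$ in $S$, the following can be done in linear time.
\begin{enumerate}
\item[(i)] Find a local geodesic word representing $u$.
\item[(ii)] Find a word $c$ and one of the following: a word in some $S_j$ representing $c^{-1}uc$; an element of
finite order, from a fixed finite list, equal to $c^{-1}uc$; or a bounded integer $k\geq1$ and a non-empty word $U$
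representing $c^{-1}u^kc$, such that $U^\infty$ is a local geodesic.
\end{enumerate}
The words obtained have size $O(n)$.
\end{lem}

\demo (i) Keep the word as a doubly linked list, and apply moves until none is possible. Keep each parabolic letter
both in the calculator of its subgroup and as a linked list holding its spelling. Whenever such a letter is created or
changed, compare it with $1$ and with the elements of $\Phi$. Each comparison consists of a multiplication, a test and
the inverse multiplication. Whether a move applies at a given position is then decided from the table in constant
time. Maintain a list of positions to be examined, which initially contains all positions and receives the $O(1)$
affected positions after each move.

There are at most $n$ moves. Each needs $O(1)$ steps and $O(1)$ calculator operations, and adds $O(1)$ to the size. So
the time and the final size are $O(n)$, and Lemma~\ref{moves} applies.

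(ii) Do the same with the cyclic word $u$. Stop as soon as one of the following holds:
\begin{enumerate}
\item[(a)] the cyclic word is a single long letter;
\item[(b)] it has at most $K+2$ letters, all short;
\item[(c)] the associated bi-infinite periodic word admits no move.
\end{enumerate}
If neither (a) nor (b) holds, any move on the periodic word can be performed on the cyclic word. This is clear if
there are more than $K+2$ letters. If there is a long letter, then $w$ lies between two consecutive copies of it, and
the only possible coincidence of positions is that $y$ and $z$ are both this letter. In that case (M1) replaces the
cyclic word $yw$ by $(f'yf)w'$, and (M2) replaces it by a single letter.

To find $c$, regard the spellings as one cyclic list of generators, with a marker from which it reads $c^{-1}uc$.
Initially $c$ is empty. Each move, and each deletion of a trivial letter, replaces a segment of this list by a word of
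bounded length with the same value. If the marker lies inside that segment, first advance it to the end of the
segment, appending the generators passed to $c$. These generators are then deleted, so the total cost is $O(n)$. At the
end, advance the marker to the beginning of a letter in the same way.

In case (a) we have the first outcome. In case (c) we have the third, with $k=1$, by Lemma~\ref{moves}. Case (b)
involves finitely many words, and we store an outcome for each of them. One always exists: a loxodromic element has a
power with translation length greater than $K+2$, and for this power the procedure must end in case~(c). $\Box$

\begin{lem}\label{lines}
Let $U,V$ be non-empty words of total size $n$ such that $U^\infty$ and $V^\infty$ are local geodesics. One can decide
in linear time whether there are $g\in G$ and non-zero integers $p,q$ with $g^{-1}U^pg=V^q$, and find them.
\end{lem}

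\demo In this proof a path is regarded as its sequence of vertices. We give an edge from $x$ to $x'$ a \emph{name}
which depends only on $x^{-1}x'$ and determines it. The name is $x^{-1}x'$ itself if this lies in $S$. Otherwise it
consists of the unique $j$ with $x^{-1}x'\in H_j$, and the normal form of $x^{-1}x'$ in $H_j$. We order names
lexicographically.

Let $\gamma$ be the line labelled $U^\infty$ with $\gamma(0)=1$. If $U$ has $m$ letters, then
$\gamma(i+m)=U\gamma(i)$. Let $\mathcal L(U)$ be the set of all oriented bi-infinite local geodesics which lie in a
bounded neighbourhood of $\gamma$. It contains $\gamma$.

By hyperbolicity, all members of $\mathcal L(U)$ lie within a constant distance $D$ of $\gamma$, independent of $U$.
Take a long subpath of one of them, and join its ends to $\gamma$ by paths of length at most $D$. These two paths and
a segment of $\gamma$ form a quasi-geodesic with uniform constants. Apply (R3) to the middle vertex of the subpath,
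which is far from the two joining paths. We conclude that, for a constant $\epsilon$ independent of $U$, all the
vertices of all members of $\mathcal L(U)$ lie in
 $$
X=\{\gamma(i)f \;:\; i\in\Z,\ |f|_S\leq\epsilon\}.
 $$
If $\gamma(i)f$ and $\gamma(i')f'$ are equal or adjacent in $\Gamma$, then $|i-i'|$ is bounded. So the subgraph of
$\Gamma$ induced on $X$ has bounded valence, and has $O(m)$ orbits of vertices under $\gen U$.

A \emph{node} is a subpath with $K$ edges of a member of $\mathcal L(U)$. A \emph{successor} of a node is a node whose
first $K-1$ edges are the last $K-1$ edges of the given one. Each node $\xi$ has finitely many successors, and at least
one. Let $\sigma(\xi)$ be the successor whose last edge has the least name. Call a member of $\mathcal L(U)$
\emph{special} if it is invariant under a non-trivial power of $U$, and each of its nodes $\xi$ is followed by
$\sigma(\xi)$.

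The map $\sigma$ induces a self-map of the finite set of $\gen U$-orbits of nodes. A cycle of this map, of length $r$,
lifts to a local geodesic which some power $U^k$ shifts forward by $r$ edges. Here $k\neq0$, since a bi-infinite local
geodesic is not closed. Thus the cycles give special lines, and every special line arises in this way. In particular,
special lines exist.

Suppose that $g^{-1}U^pg=V^q$ with $p,q\neq0$. Then $g$ sends $\mathcal L(V)$ onto $\mathcal L(U)$ and preserves names.
So it sends special lines to special lines. Hence every special line of $V$ has the same sequence of names, up to
shift, as some special line of $U$. Conversely, suppose that two special lines have the same sequence of names up to
shift, and that they come from cycles with data $(r,k)$ for $U$ and $(r',k')$ for $V$. Let $g$ send a vertex of the
line of $V$ to the matching vertex of the line of $U$. Then $g$ sends one line to the other. Both $U^{kr'}$ and
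$gV^{k'r}g^{-1}$ shift the latter by $rr'$ edges, so these two elements are equal.

It therefore suffices to compare one cycle for $V$ with all the cycles for $U$. We now compute the cycles. For
$0\leq i<m$ and each of the boundedly many relevant triples $(f,i',f')$, apply Lemma~\ref{dehn}(i) to
$f^{-1}\gamma(i)^{-1}\gamma(i')f'$, spelled using the part of $U^\infty$ between $i$ and $i'$. By (R1), the output is
empty if the two vertices are equal, and is a single letter if they are adjacent. In the second case we compute its
name. Each letter of $U$ enters into boundedly many of these computations. So in time $O(n)$ we obtain the quotient by
$\gen U$ of the graph induced on $X$, with the names of its edges, whose total length is $O(n)$. For each edge we also
record the change in the index $i$, from which the integers $k$ are found.

Next list, modulo $\gen U$, the geodesics with $K$ edges and with vertices in $X$. By Lemma~\ref{moves}, these are the
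paths with $K$ edges that admit no move. There are $O(m)$ of them. Link two of them when they overlap as in the
definition of a successor. Repeatedly delete those with no incoming link or no outgoing link; this takes linear time.
The survivors are those which extend to bi-infinite local geodesics in $X$, so they are exactly the nodes. Comparing
names now gives $\sigma$, and hence its cycles, in time $O(n)$.

The cycles are disjoint, so their sequences of names have total length $O(n)$. We compare them with one cycle for $V$
by Lemma~\ref{kmp}. If there is a match, we may take the two matching vertices in the first periods of $U^\infty$ and
$V^\infty$, up to elements of $S$-length at most $\epsilon$. This gives $g$ as a word of length $O(n)$. $\Box$

\bigskip

\noindent \emph{Proof of Proposition~\ref{red}.} Trivial elements are recognized by Lemma~\ref{dehn}(i), so assume that
$u,v\neq1$. Apply Lemma~\ref{dehn}(ii) to both. Each is either conjugated into some $H_j$, or found to be loxodromic. If
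exactly one is loxodromic, they are not conjugate. If $u\in H_i$ and $v\in H_j$ then, by (R4), they are conjugate in $G$
if and only if $i=j$ and they are conjugate in $H_i$. This is solved in linear time because $H_i$ is fast.

Suppose that both are loxodromic. By Lemma~\ref{lines}, either no non-trivial powers of $u$ and $v$ are conjugate, or
we find $g$ and $p,q\neq0$ with $g^{-1}u^pg=v^q$. In the latter case we claim that $u$ and $v$ are conjugate if and only
if $p=q$, and that $g^{-1}ug=v$ when this happens.

If $u$ and $v$ are conjugate, then so are $v^p$ and $v^q$. Translation lengths give $|p|=|q|$. So an element
conjugating $v^p$ to $v^q$ lies in the cyclic group $E(v)$, and $p=q$. Conversely, if $p=q$ then $g^{-1}ug$ commutes
with $v^p$, and so lies in $E(v)$. It has the same $p$-th power as $v$ in this infinite cyclic group, so it equals $v$.
$\Box$

\section{The power conjugacy problem}\label{power}

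Lemmas~\ref{axes} and~\ref{lines} compare axes of elements with different translation lengths, so little needs to be
added. Write $u\approx v$ if some non-trivial powers of $u$ and $v$ are conjugate. Witnesses for this relation can be
composed: if $g^{-1}u^pg=w^q$ and $g'^{-1}w^{p'}g'=v^{q'}$, then
\begin{equation}\label{compose}
(gg')^{-1}u^{pp'}(gg')=v^{qq'}.
\end{equation}

\noindent \emph{Proof of Theorem~\ref{pcp}.} We may assume that $u,v\neq1$. Suppose first that $G$ is polynomial
fibred, and use induction on the rank. In rank zero we have $u^{\chi(v)}=v^{\chi(u)}$. In positive rank, apply
Lemma~\ref{britton}(ii). If exactly one of $u,v$ is hyperbolic on $T$, then $u\not\approx v$.

Suppose that both are hyperbolic. Running the test for both $v$ and $v^{-1}$, we may look for positive exponents only.
If $g^{-1}u^pg=v^q$ with $p,q>0$, then $g$ sends the oriented axis of $v$ to that of $u$, and
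$\ell(v)\chi(u)=\ell(u)\chi(v)$. Conversely, if this equation holds and Lemma~\ref{axes} finds an element $g$, then
$g^{-1}u^{\ell(v)}g=v^{\ell(u)}$ by Lemma~\ref{basic}(i).

Suppose that both lie in vertex groups. Form a graph with vertices $u$, $v$ and the elements $a_e$. Join $a_e$ to
$a_{\bar e}$, and join two elements of the same vertex group if they are related by $\approx$ in that group. By
induction this takes linear time. If $g^{-1}u^pg=v^q\neq1$, then $u^p$ fixes the lift of a reduced path for $g$ from the
vertex of $u$ to that of $v$. As in the proof of Theorem~\ref{poly}, this gives a route from $u$ to $v$ in the graph.
Conversely, if there is a route then there is one of bounded length, and~(\ref{compose}) yields $g$, $p$ and $q$. The
exponents remain polynomially bounded.

Now let $G$ be any finitely generated free-by-cyclic group. If $G/F$ is infinite, then $G$ is torsion-free and we use
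the relatively hyperbolic structure from Lemma~\ref{struct}. If $G/F$ is finite, then $G$ is hyperbolic and we use the
empty family of subgroups. Apply Lemma~\ref{dehn}(ii) to $u$ and $v$. If the outcomes are of different kinds, then
$u\not\approx v$. Two elements of finite order are dealt with by a finite table, and two loxodromic elements by
Lemma~\ref{lines}. Finally, if $u\in H_i$ and $v\in H_j$, then (R4) shows that $u\approx v$ in $G$ if and only if $i=j$
and $u\approx v$ in $H_i$. This is the polynomial case, which we have already settled. $\Box$

\end{document}
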